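\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\NN{\mathbf{N}}
\def\PP{\mathbf{P}}
\def\EE{\mathbf{E}}
\def\OL{\mathcal{O}}
\def\TT{\mathcal{T}}
\def\Lo{\mathcal{L}}
\def\La{\Lambda}
\def\m{\mathfrak{m}}
\def\q{\mathfrak{q}}
\def\rr{\mathfrak{r}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Sur{\mathrm{Sur}}
\def\Spec{\mathrm{Spec}}
\def\rhobar{\overline{\rho}}
\def\Qbar{\overline{\Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Classical Points on Nearly Ordinary Families of Almost Every Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a number field and $\rhobar$ an $n$-dimensional nearly ordinary mod $p$ representation of $G_K$ with large image. When $K$ has a complex place or $n\ge 3$, conjectures of Calegari--Mazur and Ash--Pollack--Stevens predict that a nearly ordinary family has a Zariski dense set of automorphic points only for functorial reasons. We prove that, for a set of Steinberg levels of logarithmic density one, automorphic points are dense in no positive dimensional component of the deformation space. All weights and all levels at $p$ are allowed at once. If $K$ is totally complex or $n$ is odd, the whole space has only finitely many automorphic points. These unconditional results follow from a general principle: at almost every level, the deformation ring behaves like a generic complete intersection over weight space.
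\end{abstract}

\section{Introduction}

Let $K$ be a number field, let $n\ge2$, and let $p>2n(n-1)+1$ be a prime that splits completely in $K$. (For $n=2$ the inequality says $p\ge7$.) Let $\F$ be a finite field of characteristic $p$, put $\OL=W(\F)$, and fix a continuous representation
$$\rhobar:G_K\longrightarrow\GL_n(\F).$$
Write $M=\mathrm{ad}^0(\rhobar)$, and write $\omega$ for the mod $p$ cyclotomic character. Let $S$ be a finite set of places containing those above $p$ and $\infty$ and those where $\rhobar$ ramifies. We assume the following throughout.
\begin{itemize}
\item[(H1)] The image of $\rhobar$ contains $\SL_n(\F)$.
\item[(H2)] For $v|p$, we are given a full flag stable under $\rhobar(G_v)$. The diagonal characters of the resulting upper triangular representation satisfy $\overline\psi_{v,i}/\overline\psi_{v,j}\ne1,\omega$ for $i<j$.
\item[(H3)] At each other finite $v\in S$, we are given a liftable deformation condition whose tangent space has dimension $\dim H^0(G_v,M)$.
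\end{itemize}
For example, (H3) holds with no condition imposed at $v$ if $H^2(G_v,M)=0$, which is the assumption of \cite[Theorem 1.5]{CM}.

A prime $\q\notin S$ of norm $q$ is {\bf admissible} if $\rhobar(\mathrm{Frob}_\q)$ has distinct eigenvalues $\alpha_1,\dots,\alpha_n\in\F$, and $\alpha_i=q\alpha_j$ holds exactly for $(i,j)=(1,2)$. These are the usual level raising primes. A {\bf level} is a squarefree product $N$ of admissible primes. Let $R_N$ be the universal ring for deformations of $\rhobar$ that are nearly ordinary above $p$, satisfy the conditions (H3), are Steinberg at the primes dividing $N$ (see \S\ref{admissible}), and are unramified elsewhere. We fix the determinant to be the Teichm\"uller lift of $\det\rhobar$, which is only a normalization of the twist.

A $\Qbar_p$-point of $R_N$ is {\bf classical} if a twist of the corresponding representation is attached to a cuspidal cohomological automorphic representation $\pi$ of $\GL(n)_{/K}$. Neither the weight of $\pi$ nor its level at $p$ is restricted. We use only that the representation is Hodge--Tate, with the weights prescribed by $\pi_\infty$. As in \cite[\S8.1]{CM}, we take this to be part of the meaning of ``attached''; for CM fields, see \cite{AHTW}.

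For $n=2$, Calegari and Mazur \cite{CM} conjectured that classical points can be dense in a family over a field with a complex place only if the family arises from base change or complex multiplication. Ash, Pollack and Stevens \cite{APS} made a similar prediction for $\GL(n)_{/\Q}$. We prove these predictions at almost all levels. Here a statement holds for {\bf almost all} $N$ if the exceptions have logarithmic density zero, that is, if
$$\sum_{|N|\le X,\ N\text{ exceptional}}\frac1{|N|}=o\Bigl(\sum_{|N|\le X}\frac1{|N|}\Bigr),$$
where $N$ runs over levels and $|N|$ is the norm. We begin with the basic case.

\begin{theorem}\label{bianchi}
Let $K$ be imaginary quadratic and $n=2$. For almost all $N$, the scheme $\Spec(R_N)$ is flat of pure relative dimension one over $\OL$, and has only finitely many classical points. If $\F\ne\F_p$, then for almost all $N$ it has none.
\end{theorem}

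The general statement involves three integers. The ring $R_N$ is an algebra over the coordinate ring $\La$ of weight space, which is a power series ring over $\OL$ in
$$D=(n-1)[K:\Q]$$
variables. The {\bf defect} is
$$\ell=\sum_{v|\infty}\dim H^0(G_v,M)-[K:\Q]\frac{n(n-1)}2 .$$
A complex place contributes $n-1$ to $\ell$, and a real place contributes at least $\lceil n/2\rceil-1$. Finally, let $K_0$ be the maximal totally real subfield of $K$, and put
$$D_0=\begin{cases}(n-1)[K_0:\Q]&\text{if $K$ contains a CM field,}\\ \lfloor n/2\rfloor\,[K_0:\Q]&\text{otherwise.}\end{cases}$$

\begin{theorem}\label{main}
Suppose that $K$ has a complex place or that $n\ge3$, so that $\ell\ge1$ and $D_0<D$. The following hold for almost all $N$.
\begin{enumerate}
\item The ring $R_N$ is finite over $\La$. If $D\ge\ell$, it is a flat complete intersection over $\OL$ of relative dimension $D-\ell$. If $D<\ell$, it is a finite ring.
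\item The Zariski closure of the classical points in $\Spec(R_N[1/p])$ has dimension at most $\max(D_0-\ell,0)$. In particular, it contains no component of positive dimension. It is finite if $K$ is totally complex or $n$ is odd.
\item If $D_0<\ell\,[\F:\F_p]$, there are no classical points.
\end{enumerate}
\end{theorem}

Theorem \ref{bianchi} is the case $D=2$, $D_0=\ell=1$. The same numbers occur for $\GL(3)_{/\Q}$ when complex conjugation is not scalar.

We deduce Theorem \ref{main} from a result that makes no reference to automorphic forms. Put $P_g=\La[[x_1,\dots,x_g]]$. Every $R_N$ has a presentation $P_g/(f_1,\dots,f_{g+\ell})$ for some $g$. Let $\Omega_g$ be the compact group of $(g+\ell)$-tuples of elements of the maximal ideal of $P_g$. Call a class $\mathcal C$ of $\La$-algebras, closed under isomorphism, {\bf thin} if for every $g$ the closure of $\{f\in\Omega_g: P_g/(f)\in\mathcal C\}$ has Haar measure zero.

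\begin{theorem}\label{generic}
If $\mathcal C$ is thin, then $R_N\notin\mathcal C$ for almost all $N$.
\end{theorem}

\noindent{\bf Remarks}:
\begin{enumerate}
\item We do not prove the conjecture of Calegari and Mazur for every family. The residual representation is fixed, and the exceptional levels are not determined. Some exceptions are unavoidable, since (H1) allows $\rhobar$ to be a base change. Our results concern actual classical points, and not the infinitesimal formulation in \cite[Conjecture 1.3]{CM}.
\item Calegari and Mazur gave two kinds of unconditional evidence. They showed by computation that a $3$-adic family over $\Q(\sqrt{-2})$ is not of parallel weight. They also used Ramakrishna's method \cite{Ra} to construct, for a given $\rhobar$ over an imaginary quadratic field, a non-parallel family at a specially chosen level. Childers \cite{Ch} extended that construction to other groups. Serban \cite{Se} treated unbounded level at $p$ by a $p$-adic Manin--Mumford argument, and obtained examples by computation. The evidence in \cite{APS} is computational as well. Theorem \ref{main} applies to every component, at almost every level, over any number field.
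\item The assertions about classical points pass to quotients of $R_N$. They therefore apply to a Hida Hecke algebra whenever it is known to be such a quotient.
\end{enumerate}

The difficulty is that $R_{N\q}$ is not determined by $R_N$ and a Frobenius element at $\q$. It also depends on the behaviour at $\q$ of classes ramified at $\q$. This is an invariant of the same nature as the spin of \cite{FIMR}, and we have no control over it. Instead, we count deformations to finite rings, one small extension at a time. A typical such deformation of level $N$ is unramified at many primes dividing $N$. We vary several of these together, and their mutual interactions supply the cancellation we need.

Several ingredients have precedents. The use of two primes to avoid this kind of obstacle goes back to Khare, Larsen and Ramakrishna \cite{KLR}. Bilinear cancellation is a standard tool in the statistics of Selmer groups \cite{HB,Sm}, as are random walks on Selmer ranks \cite{KMR} and counts of surjections \cite{SW}. The analytic input is a theorem of Lemke Oliver and Smith \cite{LOS}.

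Section \ref{deformation} collects the deformation theory. In section \ref{random} we introduce random levels and bound their Selmer groups. Section \ref{counting} contains the main count. We prove Theorem \ref{generic} in section \ref{genericrings} and Theorem \ref{main} in section \ref{classical}.

\section{Deformation Theory}\label{deformation}

Let $L$ be the field cut out by $\rhobar$ and $\omega$. The commutator subgroup of $\Gal(L/K)\subset\GL_n(\F)\times\F_p^\times$ is $\SL_n(\F)\times\{1\}$, and its index is prime to $p$. The trace pairing identifies the Cartier dual $M^*$ with $M(1)$.

\subsection{Admissible primes}\label{admissible}

Admissibility is a condition on Frobenius in $\Gal(L/K)$, and we use the same word for elements of any Galois group mapping onto $\Gal(L/K)$. Such elements exist. Choose $\gamma\in G_K$ such that $t=\omega(\gamma)$ generates $\F_p^\times$. Then $q=t^n$ has order greater than $2n-2$. Put $(e_1,\dots,e_n)=(1,0,3,5,\dots,2n-3)$. The diagonal matrix with entries $\det\rhobar(\gamma)\,t^{-\sum e_j}q^{e_i}$ has the same determinant as $\rhobar(\gamma^n)$, so together with $q$ it gives an element of $\Gal(L/K)$. This element is admissible. Hence admissible primes have a positive density $\alpha$.

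Let $\q$ be admissible. Choose a place of $\overline K$ above $\q$, an arithmetic Frobenius $\sigma_\q$, and a generator $\tau_\q$ of tame inertia.

\begin{lemma}
Every lift $\rho$ of $\rhobar|_{G_\q}$ has, in a suitable basis, the form
$$\rho(\sigma_\q)=\mathrm{diag}(a_1,\dots,a_n),\qquad\rho(\tau_\q)=1+sE_{12},\qquad s(a_1/a_2-q)=0,$$
where $a_i$ lifts $\alpha_i$.
\end{lemma}

\begin{proof}
The lift is tame, and $\rho(\sigma_\q)$ can be diagonalized by Hensel's lemma. Let $J$ be the ideal generated by the entries of $Y=\rho(\tau_\q)-1$ other than the $(1,2)$ entry. The entries of $Y^2$ lie in $\m J$. The relation $\sigma\tau\sigma^{-1}=\tau^q$ gives $(a_i/a_j-q)Y_{ij}\in\m J$. So $J=\m J$, and $J=0$. The same relation now gives the last equation.
\end{proof}

Put $u_\q(\rho)=a_1/a_2-q$, which is independent of the choices. The {\bf Steinberg} condition is $u_\q(\rho)=0$. It is liftable, and its tangent space has dimension $n-1=\dim H^0(G_\q,M)$. If $\rho$ is unramified at $\q$ and $u_\q(\rho)=0$, we say that $\q$ is {\bf special} for $\rho$.

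We need three linear functionals on local cohomology.
\begin{itemize}
\item The differential of $u_\q$ is the functional $u_\q(c)=q\,(c(\sigma_\q)_{11}-c(\sigma_\q)_{22})$ on $H^1(G_\q,M)$. The entries are taken in an eigenbasis of $\rhobar(\sigma_\q)$.
\item For each admissible $\sigma\in\Gal(L/K)$, the space $M^*/(\sigma-1)M^*$ is a line. Fix an identification of it with $\F$. For an unramified class $\phi\in H^1(G_\q,M^*)$, let $b_\q(\phi)\in\F$ be the image of $\phi(\sigma_\q)$.
\item Define $s_\q$ on $H^1(G_\q,M)$ by requiring that the Tate pairing with an unramified $\phi$ be $\langle c,\phi\rangle_\q=s_\q(c)b_\q(\phi)$. Thus $s_\q(c)=0$ exactly when $c$ is unramified.
\end{itemize}

\subsection{Weights and Selmer groups}

Let $\TT\simeq\Z_p^D$ be the product over $v|p$ of the groups $(1+p\Z_p)^n/(\text{diagonal})$, and let $\La=\OL[[\TT]]$. If a nearly ordinary deformation has diagonal characters $\psi_{v,i}$, its {\bf weight} is the character $t\mapsto\prod\psi_{v,i}(t_{v,i})$ of $\TT$. This makes $R_N$ a $\La$-algebra. A deformation to a $\La$-algebra will always be required to have the weight given by the algebra structure.

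The tangent space of $R_N/\m_\La R_N$ is a Selmer group $H_N\subset H^1(K,M)$. Let $h(N)$ be its dimension, and let $H_N^\perp\subset H^1(K,M^*)$ be the dual Selmer group.

\begin{lemma}\label{presentation}
We have $\dim H_N^\perp=h(N)+\ell$. The kernel of any $\La$-algebra surjection $P_g\to R_N$ can be generated by $g+\ell$ elements.
\end{lemma}

\begin{proof}
For $v|p$, let $\mathfrak n\subset\mathfrak b\subset M$ be the strictly upper triangular and upper triangular subspaces. By (H2), $H^0(G_v,M/\mathfrak b)=0$ and $H^2(G_v,\mathfrak n)=0$. So near ordinarity is a deformation condition, and it is liftable with any prescribed lift of the weight. By the local Euler characteristic formula, its tangent space in fixed weight has dimension $\dim H^0(G_v,M)+n(n-1)/2$. At the other finite places the dimension is $\dim H^0(G_v,M)$. The first claim is now the Greenberg--Wiles formula.

Since all local conditions are liftable over $\La$, obstructions lie in the dual of $H_N^\perp$. A presentation with $h(N)$ variables therefore needs at most $h(N)+\ell$ relations (see \cite{Bo} or \cite[\S2.2]{CHT}). Each further variable requires one further relation.
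\end{proof}

Let $Q$ be a finite set of admissible primes not dividing $N$. Poitou--Tate duality gives the following two statements.
\begin{itemize}
\item[(PT1)] Let $(s'_\q)\in\F^Q$. There is a class $c\in H^1(K,M)$ satisfying the conditions of $H_N$ away from $Q$, with $s_\q(c)=s'_\q$ for $\q\in Q$, if and only if $\sum s'_\q b_\q$ vanishes on $H_N^\perp$.
\item[(PT2)] Let $(a_\q)\in\F^Q$, and suppose that $\sum a_\q u_\q$ vanishes on $H_N$. Then there is a class $\phi\in H^1(K,M^*)$ satisfying the conditions of $H_N^\perp$ away from $Q$, with $\langle c,\phi\rangle_\q=a_\q u_\q(c)$ for all $\q\in Q$ and all unramified $c\in H^1(G_\q,M)$.
\end{itemize}
The kernel of $u_\q$ on $H_N$ equals the kernel of $s_\q$ on $H_{N\q}$. Hence
\begin{equation}\label{step}
|h(N\q)-h(N)|\le1.
\end{equation}
If $b_\q$ is nonzero on $H_N^\perp$, then $s_\q$ vanishes on $H_{N\q}$ by (PT1). Therefore
\begin{equation}\label{down}
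u_\q|_{H_N}\ne0\ \text{ and }\ b_\q|_{H_N^\perp}\ne0\quad\Longrightarrow\quad h(N\q)=h(N)-1.
\end{equation}

\subsection{Galois images}

We use two standard facts. First, $H^1(\SL_n(\F),M)=0$ (see \cite{CPS}, and \cite[Lemma 2.48]{DDT} for $n=2$). So $H^1(\Gal(L/K),M)$ and $H^1(\Gal(L/K),M^*)$ vanish. Second, $M$ is absolutely irreducible under $\SL_n(\F)$, and its Frobenius twists are pairwise non-isomorphic. Thus $M$ is an irreducible $\F_p[\SL_n(\F)]$-module with endomorphism ring $\F$. It follows that every submodule of $M\otimes_\F V$, with trivial action on $V$, has the form $M\otimes V'$. Since $\omega\ne1$, it also follows that $M\not\simeq M^*$ as $\F_p[G_K]$-modules.

From now on, $B$ denotes a local $\La$-algebra of finite cardinality with residue field $\F$. Let $\Sur(R_N,B)$ be the set of $\La$-algebra surjections, whose elements we view as deformations. Note that
\begin{equation}\label{trivial}
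\#\Sur(R_N,B)\le|\m_B|^{h(N)}.
\end{equation}
For $\rho\in\Sur(R_N,B)$, let $E(\rho)$ be the field cut out by $\rho$ and $\mu_{p^m}$, where $p^m$ is the characteristic of $B$. For admissible $\q\nmid N$, the value $u_\q(\rho)$ is a function of the Frobenius in $\Gal(E(\rho)/K)$.

\begin{lemma}\label{special}
The proportion of admissible elements of $\Gal(E(\rho)/K)$ at which this function vanishes is $1/|\m_B|$.
\end{lemma}

\begin{proof}
We first show that $\rho(G_K)\supset\SL_n(B)$, by an argument going back to Boston \cite{Bos}. Put $\Gamma_j=\rho(G_K)\cap(1+M_n(\m_B^j))$. Then $\Gamma_1/\Gamma_2=M\otimes V'$ for a subspace $V'\subset\m_B/\m_B^2$. If $V'$ were proper, there would be a quotient $A$ of $B$ of length two over which $\rho$ factors through the image of $\rhobar$.

If $A=\F[\epsilon]$, this deformation is trivial, by the vanishing of $H^1$. That contradicts the surjectivity of $R_N\to A$, because $R_N$ is a quotient of the unrestricted deformation ring. If $A=\OL/p^2$, a transvection $1+E$ would have a lift of order $p$. But for $p\ge5$ every lift has $p$-th power $1+pE$. So $V'=\m_B/\m_B^2$. Since $[M,M]=M$, taking commutators gives $\Gamma_j/\Gamma_{j+1}=M\otimes\m_B^j/\m_B^{j+1}$ for all $j$, which proves the inclusion.

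As $\SL_n(B)$ is perfect, $\Gal(E(\rho)/K)$ contains $\SL_n(B)\times\{1\}$. Fix the residual image and the cyclotomic character of an admissible element. Its image under $\rho$ then ranges uniformly over all lifts with the prescribed determinant. For $x\in1+\m_B$, multiplying each lift by $\mathrm{diag}(x,x^{-1},1,\dots,1)$ in its own eigenbasis permutes these lifts and multiplies $a_1/a_2$ by $x^2$. Hence $a_1/a_2-q$ is uniformly distributed in $\m_B$.
\end{proof}

\begin{lemma}\label{independent}
Let $U\subset H^1(K,M)$ and $U'\subset H^1(K,M^*)$ be finite dimensional subspaces. Let $E_1$ be the extension of $E(\rho)$ cut out by $U$, and $E_2$ the extension of $E_1$ cut out by $U'$.
\begin{enumerate}
\item The maps $G_L\to\Hom_\F(U,M)$ and $G_{E_1}\to\Hom_\F(U',M^*)$ are surjective.
\item If $c\in H^1(K,M)$ is ramified at a prime that is unramified in $E_1$, then $c$ maps $G_{E_2}$ onto $M$.
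\end{enumerate}
\end{lemma}

\begin{proof}
No nonzero class restricts to zero on $G_L$. By the description of submodules above, $G_L$ therefore surjects onto each of the two targets in (1). The group $\Gal(E_1/L)$ has a $G_K$-stable filtration with quotients $M$ or $\F_p$. So it has no quotient $M^*$, and the second map remains surjective on $G_{E_1}$.

In (2), the restriction of $c$ to $G_{E_1}$ is nonzero. The group $\Gal(E_2/E_1)$ is a power of $M^*$, and so has no nonzero equivariant map to $M$. Hence $c$ is nonzero on $G_{E_2}$, and its image is $M$.
\end{proof}

\section{Random Levels}\label{random}

\subsection{The Chebotarev theorem at a random level}

Let $X\to\infty$. Define a random level $\NN$ by including each admissible prime of norm $q\le X$ independently, with probability $1/(q+1)$. The probability of a level $N$ composed of such primes is proportional to $1/|N|$.

A set of levels that has probability $o(1)$ has logarithmic density zero. Indeed, it suffices to see that $\sum_{|N|\le X}1/|N|\gg\prod_{q\le X}(1+1/q)$, the product being over admissible primes. In the model with parameter $X^{1/3}$, the mean of $\log|\NN|$ is at most $(\frac13+o(1))\log X$, so at least half the mass has norm at most $X$. By Mertens' theorem, passing from $X^{1/3}$ to $X$ changes the product by a bounded factor.

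Put $y=\exp((\log X)^{1/10})$. Call an admissible prime {\bf large} if $y<q\le X$, and put
$$\nu=\sum_{\q\text{ large}}\frac1q\sim\frac9{10}\,\alpha\log\log X.$$
By Chebyshev's inequality, with probability $1-o(1)$ the level $\NN$ has $(1+o(1))\nu$ large prime factors and $(\frac19+o(1))\nu$ others. A {\bf random prime} is a large prime $\q$ chosen with probability $1/(\nu q)$, together with a Haar random place of $\overline K$ above it.

\begin{definition}
Fix an integer $d$ and a function $\eta_d(X)\to0$. A level $N$ is {\bf regular} if $\log|N|\le(\log X)^2$ and the following holds. For every Galois extension $E/K$ of degree at most $d$, containing $L$ and unramified outside $S$ and $N$, the Frobenius of a random prime is within $\eta_d(X)$, in total variation, of the uniform distribution on the admissible elements of $\Gal(E/K)$.
\end{definition}

Divisors of a regular level are regular. A random prime divides a given regular level, or equals another random prime, with probability $o(1)$. We ignore these events when averaging bounded quantities.

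\begin{lemma}\label{regular}
For each $d$ one can choose $\eta_d$ so that $\NN$ is regular with probability $1-o(1)$. The same then holds for $\NN\q\q'$, where $\q$ and $\q'$ are independent random primes.
\end{lemma}

\begin{proof}
We apply \cite[Definition 1.8 and Theorem 1.9]{LOS} with parameter $1/(4d)$. It says that there is a set of exceptional Galois extensions $E'/K$ of degree at most $d$, of which $O(\Delta^{1/(2d)})$ have absolute discriminant $\Delta_{E'}\le\Delta$, with the following property. If $E'\ne K$ has degree at most $d$ and is not exceptional, and $\chi$ is a faithful irreducible character of $\Gal(E'/K)$, then
$$\Bigl|\sum_{|\mathfrak p|\le x}\chi(\mathrm{Frob}_{\mathfrak p})\Bigr|\le\frac x{\log x}\exp(-c\sqrt{\log x})\qquad\text{for all }x\ge(\log\Delta_{E'})^{2+2d^2}.$$
Here $c>0$ and the implied constant depend only on $K$ and $d$.

If $\mathfrak e$ is the product of the primes outside $S$ that ramify in $E'$, then $\Delta_{E'}\ll|\mathfrak e|^d$. So $E'$ is unramified outside $S$ and $\NN$ with probability $O(\Delta_{E'}^{-1/d})$. The sum of these bounds over exceptional $E'$ converges. Let $\Delta_0(X)\to\infty$ slowly. With probability $1-o(1)$, every exceptional field unramified outside $S$ and $\NN$ has discriminant at most $\Delta_0$. By Markov's inequality we may also assume $\log|\NN|\le(\log X)^2$.

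A nontrivial irreducible character $\chi$ of $\Gal(E/K)$ is a faithful character for some subextension $E'$. We claim that
$$\sum_{y<|\mathfrak p|\le X}\frac{\chi(\mathrm{Frob}_{\mathfrak p})}{|\mathfrak p|}=o(\nu)$$
uniformly. If $E'$ is not exceptional, this follows by partial summation, since $y$ exceeds every fixed power of $\log X$. Otherwise it follows from the usual Chebotarev theorem, provided that $\Delta_0$ grows slowly enough. This proves the first assertion.

On the event $\q\nmid\NN$, the law of $\NN\q$ has density $k/\nu$ with respect to that of $\NN$, where $k$ is the number of large prime factors. This density tends to $1$ in $L^1$. So adjoining a random prime changes the law by $o(1)$ in total variation, which gives the second assertion.
\end{proof}

In each use of regularity below, the fields have degree bounded independently of $X$, and we take $d$ to be such a bound.

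\subsection{The size of the Selmer group}

\begin{proposition}\label{tight}
For every $H$, we have $\limsup_{X\to\infty}\PP(h(\NN)>H)\le19\,(2/3)^H$.
\end{proposition}

\begin{proof}
Let $N$ be regular with $h(N)\ge1$. Choose nonzero $c\in H_N$ and $\phi\in H_N^\perp$. By Lemma \ref{independent}(1) with $B=\F$, the pair $(u_\q(c),b_\q(\phi))$ is asymptotically uniform in $\F^2$ for a random prime $\q$. Since $(6/7)^2>0.7$, (\ref{down}) shows that $h(N\q)=h(N)-1$ with probability at least $0.7$ when $X$ is large.

Condition on the product $N_0$ of the prime factors of $\NN$ that are not large, and on the number $k$ of large ones. By (\ref{step}) we may assume that $h(N_0)\le k/8$, and also that $k\le2\nu$. The large factors are distributed as $k$ independent random primes conditioned to be distinct. A coincidence has probability at most $k^2/(\nu y)=o(1)$, so we may drop that conditioning.

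Put $N_j=N_0\q_1\cdots\q_j$. Let $Z_j=(3/2)^{h(N_j)}$ if $N_j$ is a regular level, and $Z_j=0$ otherwise. Since $0.7\cdot\frac23+0.3\cdot\frac32=\frac{11}{12}$, we have $\EE Z_{j+1}\le\frac{11}{12}\EE Z_j+\frac32$. Hence
$$\EE Z_k\le(11/12)^k(3/2)^{k/8}+18\le19,$$
and Markov's inequality and Lemma \ref{regular} finish the proof.
\end{proof}

\section{Counting Deformations}\label{counting}

The aim of this section is the following bound.

\begin{proposition}\label{moment}
For every $B$ and every $H$,
$$\limsup_{X\to\infty}\EE\bigl[\#\Sur(R_\NN,B)\cdot1_{h(\NN)\le H}\bigr]\le|\m_B|^{-\ell}.$$
\end{proposition}

This is clear for $B=\F$, and we argue by induction on $|B|$. Choose an ideal $I\subset B$ of length one, identify it with $\F$, and put $B_0=B/I$. If $\rho_0$ is a deformation to $B_0$, then $H^1(K,M)$ acts simply transitively on its lifts to $B$ with our fixed determinant, when there are any. We write this action additively.

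Suppose that $\q$ is special for $\rho_0$, and let $\rho$ be a lift. Then $u_\q(\rho)$ lies in $I=\F$. Define $s_\q(\rho)$ by applying $s_\q$ to the difference between $\rho|_{G_\q}$ and any unramified local lift. We have
$$u_\q(\rho+c)=u_\q(\rho)+u_\q(c),\qquad s_\q(\rho+c)=s_\q(\rho)+s_\q(c).$$

\subsection{Varying the special primes}

Call $N$ {\bf very regular} if it is regular and $N\q\q'$ is regular with probability $1-o(1)$. By Lemma \ref{regular}, the rate can be chosen so that $\NN$ is very regular with probability $1-o(1)$.

\begin{lemma}\label{key}
Fix $h$ and $t\ge1$. Let $N$ be very regular with $h(N)=h$, and let $\rho_0\in\Sur(R_N,B_0)$. Let $\q_1,\dots,\q_t$ be independent random primes, conditioned to be prime to $N$ and special for $\rho_0$. Then the expected number of elements of $\Sur(R_{N\q_1\cdots\q_t},B)$ lifting $\rho_0$ is at most
$$|\F|^{-\ell}+t\,|\F|^{h+2-t}+o(1),$$
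uniformly in $N$ and $\rho_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{special}, we have conditioned each prime on an event of probability $1/|\m_{B_0}|+o(1)$. So events of probability $o(1)$ remain negligible.

For $s\in\F^t$, let $\Lo(s)$ be the set of lifts $\rho$ of $\rho_0$ that satisfy the conditions of level $N$ away from the $\q_i$ and have $s_{\q_i}(\rho)=s_i$ for all $i$. It is empty or a torsor under $H_N$. The lifts to be counted lie in these sets, and have $u_{\q_i}(\rho)=0$ for all $i$.

\medskip
{\it Step 1: vectors $s$ with at most one nonzero entry.} Suppose that only $s_k$ is nonzero. Then $\Lo(s)$ depends only on $\q_k$, and we may assume that $N\q_k$ is regular. A lift that is counted belongs to $\Sur(R_{N\q_k},B)$, and the other $t-1$ primes are special for it. By Lemma \ref{special}, for a given lift each of them is special with probability $|\m_{B_0}|/|\m_B|+o(1)=|\F|^{-1}+o(1)$. So $s$ contributes at most $|\F|^{h+1-t}+o(1)$. Likewise $s=0$ contributes at most $|\F|^{h-t}+o(1)$. The total is at most $t|\F|^{h+2-t}+o(1)$.

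\medskip
{\it Step 2: the main term.} Now let $s$ have at least two nonzero entries. Fix a nontrivial additive character $\mathbf e$ of $\F$, and for $a\in\F^t$ put
$$\Psi_a=\sum_{\rho\in\Lo(s)}\mathbf e\Bigl(\sum_ja_ju_{\q_j}(\rho)\Bigr).$$
The contribution of $s$ is at most $|\F|^{-t}\sum_a\EE\Psi_a$.

Choose $i$ with $s_i\ne0$ and fix the other primes. If $\Lo(s)$ is nonempty for two values $\q,\rr$ of $\q_i$, then (PT1), applied to the difference of two lifts, shows that $b_\q=b_\rr$ on $H_N^\perp$. By Lemma \ref{independent}(1), the functional $b_{\q_i}$ is asymptotically uniform in the dual of $H_N^\perp$. Hence
$$\EE\Psi_0\le|\F|^h\,|\F|^{-(h+\ell)}+o(1).$$
Summed over $s$, the terms with $a=0$ contribute at most $|\F|^{-\ell}+o(1)$. It remains to prove that $\EE\Psi_a=o(1)$ for $a\ne0$.

\medskip
{\it Step 3: cancellation.} Choose $i$ with $a_i\ne0$, and then $k\ne i$ with $s_k\ne0$. Let $\q_k'$ be an independent copy of $\q_k$. Define $\Lo'(s)$ and $\Psi'_a$ with $\q_k'$ in place of $\q_k$. By the Cauchy--Schwarz inequality,
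$$|\EE\Psi_a|^2\le\EE\bigl[\Psi_a\overline{\Psi'_a}\bigr].$$
Fix all the primes except $\q=\q_i$. We may assume that $N\q_k\q'_k$ is regular. We show that the average of $\Psi_a\overline{\Psi_a'}$ over $\q$ is $o(1)$.

The sum $\Psi_a$ is nonzero exactly when $\Lo(s)$ is nonempty and $\sum a_ju_{\q_j}$ vanishes on $H_N$. In that case all its terms are equal. We may suppose that $\Psi_a\overline{\Psi'_a}\ne0$ for some value $\q=\rr$. For this value, choose $\rho_\rr\in\Lo(s)$ and $\rho'_\rr\in\Lo'(s)$, and put
$$c=\rho_\rr-\rho'_\rr.$$
The class $c$ satisfies the conditions of $H_N$ away from $\q_k$ and $\q_k'$, and it is ramified at $\q_k$. Moreover $a_k(u_{\q_k}-u_{\q_k'})$ vanishes on $H_N$. Let $\phi$ be a class attached to this relation by (PT2). Neither $c$ nor $\phi$ depends on $\q$.

For general $\q$, it follows from (PT1) that $\Psi_a\overline{\Psi'_a}\ne0$ if and only if
\begin{equation}\label{conditions}
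s_ib_\q=s_ib_\rr\ \text{ on }H_N^\perp,\qquad u_\q=u_\rr\ \text{ on }H_N.
\end{equation}
When this holds, there is a class $z$ satisfying the conditions of $H_N$ away from $\q$ and $\rr$, with $s_\q(z)=s_i$ and $s_\rr(z)=-s_i$. Then $\rho_\rr+z$ and $\rho'_\rr+z$ belong to the sets $\Lo(s)$ and $\Lo'(s)$ formed with $\q$. Their difference is still $c$. Therefore
$$\Psi_a\overline{\Psi'_a}=C\cdot\mathbf e\bigl(a_iu_\q(c)+a_ku_{\q_k}(z)-a_ku_{\q_k'}(z)\bigr),$$
where $C$ has absolute value $|H_N|^2$ and is independent of $\q$. Global reciprocity for $z\cup\phi$ reads
$$a_ku_{\q_k}(z)-a_ku_{\q'_k}(z)+s_ib_\q(\phi)-s_ib_\rr(\phi)=0.$$
So, up to a bounded constant, we must average the product of
$$\mathbf e\bigl(a_iu_\q(c)-s_ib_\q(\phi)\bigr)$$
with the indicator function of (\ref{conditions}).

Apply Lemma \ref{independent} to $\rho_0$, with $U=H_N$ and $U'=H_N^\perp+\F\phi$. The Frobenius of $\q$ in $\Gal(E_2/K)$ determines $b_\q(\phi)$, whether $\q$ is special, and whether (\ref{conditions}) holds. The field $E_1$ is unramified at $\q_k$, so $c$ maps $G_{E_2}$ onto $M$. Hence $u_\q(c)$ is uniformly distributed on each admissible coset of $G_{E_2}$. The extension of $E_2$ cut out by $c$ has bounded degree and is unramified outside $S$ and $N\q_k\q'_k$. Since $a_i\ne0$, regularity shows that the average is $o(1)$.
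\end{proof}

\subsection{Proof of Proposition \ref{moment}}

Fix $H$. Pass to a sequence of values of $X$ that realizes the upper limit, and along which
$$m(j)=\lim\EE\bigl[\#\Sur(R_\NN,B_0)\cdot1_{h(\NN)=j}\bigr]$$
exists for every $j$. By induction, $\sum_jm(j)\le m:=|\m_{B_0}|^{-\ell}$.

For a nonnegative function $\Phi$ of pairs $(N,\rho_0)$, write
$$\langle\Phi\rangle=\EE\sum_{\rho_0\in\Sur(R_\NN,B_0)}\Phi(\NN,\rho_0).$$
Let $k=k(N,\rho_0)$ be the number of large primes dividing $N$ at which $\rho_0$ is unramified. Such primes are special for $\rho_0$ and can be removed from the level. Conversely, any special prime not dividing $N$ can be added to it. Since the probability of $N$ is proportional to $1/|N|$, we obtain the identity
\begin{equation}\label{palm}
\bigl\langle k(k-1)\cdots(k-t+1)\,\Phi\bigr\rangle=\Bigl\langle\sum_{\q_1,\dots,\q_t}\frac{\Phi(N\q_1\cdots\q_t,\rho_0)}{|\q_1\cdots\q_t|}\Bigr\rangle.
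\end{equation}
The sum is over tuples of distinct large primes that are prime to $N$ and special for $\rho_0$. Put $\mu=\nu/|\m_{B_0}|$, which tends to infinity. The total weight of this sum is always $O(\mu^t)$, and by Lemma \ref{special} it is $(1+o(1))\mu^t$ when $N$ is regular. By (\ref{trivial}), sets of levels of probability $o(1)$ may be discarded whenever $h$ is bounded.

Fix $\eta\in(0,1)$. We first claim that
\begin{equation}\label{tail}
\bigl\langle1_{h\le H,\ k\le(1-\eta)\mu}\bigr\rangle\longrightarrow0.
\end{equation}
Apply (\ref{palm}) to the indicator function of $\{h\le H+t,\ k\le(1-\eta)\mu+t\}$, and divide by $\mu^t$. The left side is at most $(1-\eta)^tm+o(1)$. By (\ref{step}), the right side is at least the quantity in (\ref{tail}), up to $o(1)$. As $t$ is arbitrary, the claim follows.

Now let $\Phi(N,\rho_0)$ be the number of elements of $\Sur(R_N,B)$ lifting $\rho_0$ if $h(N)\le H$, and zero otherwise. Then $\Phi\le|\F|^H$, and $\langle\Phi\rangle$ is the quantity to be estimated. Again divide (\ref{palm}) by $\mu^t$. By (\ref{tail}), the left side is at least $(1-\eta)^t\langle\Phi\rangle-o(1)$. On the right, only levels with $h(N)\le H+t$ contribute. Use Lemma \ref{key} for those with $h(N)\le t/2$, and the bound $\Phi\le|\F|^H$ for the rest. This gives
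$$(1-\eta)^t\lim\langle\Phi\rangle\le m\bigl(|\F|^{-\ell}+t|\F|^{2-t/2}\bigr)+|\F|^H\sum_{j>t/2}m(j).$$
Let $\eta\to0$, and then $t\to\infty$. We obtain $\lim\langle\Phi\rangle\le m|\F|^{-\ell}=|\m_B|^{-\ell}$. \qed

\section{Generic Rings}\label{genericrings}

We now prove Theorem \ref{generic}. Fix $g$, and write $P=P_g$, with maximal ideal $\m$. When $h(N)\le g$, we choose a random presentation of $R_N$ as follows. Take $\xi_1,\dots,\xi_g$ Haar random in the maximal ideal of $R_N$, and map $P\to R_N$ by $x_i\mapsto\xi_i$. If this map is surjective, with kernel $J$, take $f_1,\dots,f_{g+\ell}$ Haar random in $J$. Call the choice {\bf successful} if the map is surjective and the $f_i$ generate $J$.

In an $\F$-vector space of dimension at most $r$, a random $r$-tuple spans with probability at least $\prod_{i\ge1}(1-|\F|^{-i})\ge5/6$. By Nakayama's lemma and Lemma \ref{presentation}, success has probability greater than $1/2$.

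Fix $j\ge1$ and a tuple $\overline f\in(\m/\m^j)^{g+\ell}$. Put $J_0=(\overline f)+\m^j$ and $B=P/J_0$. If a successful choice has $f\equiv\overline f$ modulo $\m^j$, then $J+\m^j=J_0$. Hence there is a surjection $R_N\to B$ sending each $\xi_i$ to $x_i$. For a given surjection, the $\xi_i$ have these images with probability $|\m_B|^{-g}$. Given $\xi$ with $J+\m^j=J_0$, the congruence $f\equiv\overline f$ has probability $|J_0/\m^j|^{-(g+\ell)}$. By Proposition \ref{moment},
\begin{align*}
\limsup_{X\to\infty}\PP\bigl(h(\NN)\le g,\ \text{success},\ f\equiv\overline f\bigr)
&\le|\m_B|^{-\ell}\,|\m_B|^{-g}\,|J_0/\m^j|^{-(g+\ell)}\\
&=|\m/\m^j|^{-(g+\ell)}.
\end{align*}
The last number is the Haar measure of the residue class of $\overline f$ in $\Omega_g$.

Let $Z\subset\Omega_g$ be the closure of $\{f:P/(f)\in\mathcal C\}$. Sum the inequality over the residue classes that meet $Z$, and let $j\to\infty$. Since $Z$ is closed, the total measure of these classes tends to the measure of $Z$, which is zero. Thus
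$$\PP\bigl(h(\NN)\le g,\ R_\NN\in\mathcal C\bigr)\longrightarrow0.$$
Letting $g\to\infty$ and applying Proposition \ref{tight} completes the proof. \qed

\section{Classical Points}\label{classical}

\subsection{Two thin classes}

We shall use one observation repeatedly. In a complete noetherian local ring, an ideal containing $\m^r$ is unchanged when its generators are altered by elements of $\m^{r+1}$. So having finite colength is an open condition on a tuple of generators.

\begin{lemma}\label{dimension}
Let $\mathfrak a$ be a proper ideal of $\La$. The rings $R$ with
$$\dim R/\mathfrak aR>\max(\dim\La/\mathfrak a-\ell,\,0)$$
form a thin class.
\end{lemma}

\begin{proof}
A local ring has dimension at most $r$ when some $r$ elements of its maximal ideal generate an ideal of finite colength. So the inequality is a closed condition on $f\in\Omega_g$. A non-maximal prime has infinite index in the maximal ideal, and hence measure zero. Thus, almost surely, each successive $f_i$ lowers the dimension of $P_g/(\mathfrak a,f_1,\dots,f_{i-1})$ by one, until the dimension is zero.
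\end{proof}

Taking $\mathfrak a=\m_\La$ in this proof, we also see that $P_g/(f_1,\dots,f_g)$ is almost surely finite over $\La$.

To control the level at $p$ we exclude formal subtori of weight space in characteristic $p$; compare \cite{Mo,Se}. A continuous surjection $\lambda:\TT\to\Z_p$ defines a surjection
$$\lambda:\La\longrightarrow\F[[T]],\qquad t\longmapsto(1+T)^{\lambda(t)}.$$
For a $\La$-algebra $R$, put $R_\lambda=R\otimes_{\La,\lambda}\F[[T]]$.

\begin{lemma}\label{tori}
Suppose $\ell\ge1$. Let $Z_g$ be the set of $f\in\Omega_g$ such that, for $R=P_g/(f)$, some $R_\lambda$ is infinite. Then $Z_g$ is closed and has measure zero. Outside $Z_g$, the length of $R_\lambda$ is bounded uniformly in $\lambda$ and locally uniformly in $f$.
\end{lemma}

\begin{proof}
The set of $\lambda$ is compact, and $R_\lambda$ is the quotient of $\F[[T,x_1,\dots,x_g]]$ by elements depending continuously on $(\lambda,f)$. The observation above gives both the closedness and the bound.

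For the measure, fix $f_1,\dots,f_g$ such that $R'=P_g/(f_1,\dots,f_g)$ is finite over $\La$. By Fubini's theorem, we may take $f_{g+1}=f'-a$ with $f'$ fixed and $a$ Haar random in $\m_\La$. Let $\Theta\in\La[Y]$ be a monic polynomial, of degree $r$ say, that kills $f'$ in $R'$. If $R_\lambda$ is infinite, then $\F[[T]]\to R_\lambda$ is injective, and so $\lambda(\Theta(a))=0$.

Modulo $T^{p^j}$, the map $\La\to\F[[T]]$ depends only on $\lambda$ modulo $p^j$. There are at most $p^{jD}$ such classes. For a representative $\lambda$ of one of them, $\lambda(a)$ is Haar random in $T\F[[T]]$. If $\lambda(\Theta(a))$ is divisible by $T^{p^j}$, then $\lambda(a)$ differs from a root of $\lambda(\Theta)$ by an element of valuation at least $p^j/r$. So the probability that $f\in Z_g$ is at most
$$p^{jD}\cdot r\,|\F|^{1-p^j/r},$$
which tends to zero as $j\to\infty$.
\end{proof}

\begin{lemma}\label{order}
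Suppose that $R$ has a $\Qbar_p$-point of weight $\varepsilon\chi$, where $\chi$ takes values in $1+p\Z_p$ and $\varepsilon$ has order $p^r>1$. Then some $R_\lambda$ has length at least $(p-1)p^{r-1}$.
\end{lemma}

\begin{proof}
Write $\varepsilon(t)=\zeta^{\lambda(t)}$, with $\zeta$ of order $p^r$ and $\lambda$ surjective. The reduction $R\to\overline\Z_p/p$ of the point factors through $R_\lambda$, and sends $T$ to $\zeta-1$. Hence $T^i\ne0$ in $R_\lambda$ for $i<(p-1)p^{r-1}$.
\end{proof}

\subsection{The weights of classical points}

Fix an embedding $\Qbar\subset\Qbar_p$. It identifies the places above $p$ with $\Sigma=\Hom(K,\Qbar)$. On the space of vectors in $\Q^n$ with sum zero, consider the involution $(k_1,\dots,k_n)^*=(-k_n,\dots,-k_1)$. Let $V$ be the space of families $(k_\tau)_{\tau\in\Sigma}$ of such vectors satisfying
$$k_{\iota\tau}=k_\tau^*\qquad\text{for every complex conjugation }\iota\in G_\Q.$$
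By Clozel's purity lemma, applied to all conjugates of $\pi$ \cite[Th\'eor\`eme 3.13 and Lemme 4.9]{Cl}, the Hodge--Tate weights attached to a cuspidal cohomological $\pi$ lie in $V$, once they are put in order and translated to have sum zero.

We have $\dim V\le D_0$. Indeed, the closed subgroup generated by complex conjugations has $[K_0:\Q]$ orbits on $\Sigma$, and an element of $V$ is determined by one vector for each orbit. If $K$ contains no CM field, the subgroup generated by products of two complex conjugations has the same orbits. Then $k_\tau=k_\tau^*$, which leaves $\lfloor n/2\rfloor$ parameters for each orbit.

For $w\in(S_n)^\Sigma$, let $\mathcal W_w$ be the group of characters
$$t\longmapsto\prod t_{v,i}^{k_{v,i}}$$
of $\TT$, where $k\in wV\otimes\Q_p$ has coordinates in $\Z_p$. It is a free $\Z_p$-module of rank at most $D_0$. A Hodge--Tate character of $G_{\Q_p}$ agrees with a power of the cyclotomic character on an open subgroup of inertia. Since also $p\nmid n$, we conclude:
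\begin{equation}\label{weights}
\text{a classical point has weight $\varepsilon\chi$, with $\varepsilon$ of finite order and $\chi\in\textstyle\bigcup_w\mathcal W_w$.}
\end{equation}

\subsection{Proof of Theorem \ref{main}}

We apply Theorem \ref{generic} to finitely many thin classes.

\medskip
{\it Part (1).} Use Lemma \ref{dimension} with $\mathfrak a=\m_\La$, $(p)$ and $0$. The first choice shows that $R_N$ is finite over $\La$ for almost all $N$. If $D\ge\ell$, the second gives $\dim R_N/p\le D-\ell$. Then $p,f_1,\dots,f_{g+\ell}$ is a regular sequence in $P_g$, so $R_N$ is a flat complete intersection of relative dimension $D-\ell$. If $D<\ell$, the third gives $\dim R_N=0$.

\medskip
{\it Part (2).} Let $\mathcal U_w\subset\TT$ be the common kernel of the characters in $\mathcal W_w$, and put $\mathfrak a_w=(p,\ t-1:t\in\mathcal U_w)$. Then $\dim\La/\mathfrak a_w\le D_0$. By Lemmas \ref{dimension} and \ref{tori}, for almost all $N$ we have
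$$\dim R_N/\mathfrak a_wR_N\le\max(D_0-\ell,0)\quad\text{for all }w,$$
and the lengths of the rings $(R_N)_\lambda$ are bounded. Fix such an $N$. By Lemma \ref{order}, there is an $r$ such that $\varepsilon^{p^r}=1$ in (\ref{weights}) for all classical points of $R_N$. Each classical point therefore kills one of the ideals
$$\mathfrak b_w=(t^{p^r}-1:t\in\mathcal U_w).$$
The ideals $(p,\mathfrak b_w)$ and $\mathfrak a_w$ have the same radical. Hence
$$\dim\,(R_N/\mathfrak b_wR_N)[1/p]\le\dim R_N/(p,\mathfrak b_w)R_N\le\max(D_0-\ell,0).$$
This is the required bound. Every component of $\Spec(R_N[1/p])$ has dimension $D-\ell$, which exceeds the bound when it is positive. Finally, if $K$ is totally complex or $n$ is odd, then $D_0\le(n-1)[K:\Q]/2\le\ell$.

\medskip
{\it Part (3).} Let $Z'_g\subset\Omega_g$ be the union of $Z_g$ with the set of $f$ for which $P_g/(f)$ has a $\Qbar_p$-point with weight as in (\ref{weights}). It suffices to show that $Z_g'$ is closed and has measure zero.

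Suppose that $f^{(i)}\in Z_g'$ converge to $f\notin Z_g$. For large $i$, the ring $P_g/(f^{(i)})$ has a point of weight $\varepsilon_i\chi_i$. The orders of the $\varepsilon_i$ are bounded, by Lemmas \ref{tori} and \ref{order}. After passing to a subsequence, we have $\varepsilon_i=\varepsilon$, and $\chi_i\to\chi$ in some $\mathcal W_w$. The rings $P_g/(f^{(i)})\otimes_{\La,\varepsilon\chi_i}\OL[\varepsilon]$ are infinite, and hence so is $P_g/(f)\otimes_{\La,\varepsilon\chi}\OL[\varepsilon]$. The latter is finite over $\OL[\varepsilon]$, because $f\notin Z_g$. It therefore has a $\Qbar_p$-point, and $f\in Z'_g$.

For the measure, fix $\varepsilon$ and $w$, for which there are countably many choices. Fix $f_1,\dots,f_g$ with $R'=P_g/(f_1,\dots,f_g)$ finite over $\La$. We may write $f_{g+i}=f_i'-a_i$, with the $f'_i$ fixed and $a$ Haar random in $(p\OL)^\ell$. Let $\Theta_i\in\La[Y]$ be a monic polynomial killing $f_i'$ in $R'$. If there is a point of weight $\varepsilon\chi$, then each $a_i$ is a root of the specialization of $\Theta_i$ at $\varepsilon\chi$. So it is a simple root of that polynomial or of one of its derivatives.

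The coefficients of these polynomials are locally analytic functions of $\chi\in\mathcal W_w$. By the implicit function theorem, all such $a$ lie in countably many images of analytic maps from balls in $\mathcal W_w$. Each image is covered by $O(p^{jD_0})$ balls of radius $p^{-j}$. It therefore meets $(p\OL)^\ell$ in a set of measure $O(p^{jD_0}|\F|^{-j\ell})$. This tends to zero with $j$ when $D_0<\ell[\F:\F_p]$. \qed

\end{document}
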